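# D'Ambra's theorem for smooth Lorentz metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed smooth Lorentz manifold with finite fundamental group has compact isometry group, in every dimension. This removes the analyticity hypothesis from D'Ambra's theorem. We also answer in the negative the question of D'Ambra and Gromov on the properness of the action of diffeomorphisms on Lorentz metrics.

## 1. Introduction

D'Ambra [1] proved in 1988 that a closed, simply connected, *real-analytic* Lorentz manifold has compact isometry group. Her proof uses analyticity to extend local Killing fields. The smooth case has remained open, as Melnick and Pecastaing note in their conformal analogue [8], which is also analytic.

For smooth metrics, compactness was known in dimension three (Zeghib [12, 13], with a full classification by Frances [3]). In higher dimensions it was known under extra hypotheses, such as the existence of a somewhere timelike Killing field (Piccione–Zeghib [10]).

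Zeghib [12] showed that a noncompact isometry group produces a Lipschitz foliation by totally geodesic lightlike hypersurfaces. Mounoud [9] observed that such foliations exist on $S^3\times S^3$, so their existence alone cannot settle the problem.

**Theorem A.** *Let $(M,g)$ be a closed connected $C^\infty$ Lorentz manifold. If $\operatorname{Iso}(M,g)$ is noncompact, then $\pi_1(M)$ has a finite-dimensional real linear representation with infinite image. In particular, if $\pi_1(M)$ is finite, then $\operatorname{Iso}(M,g)$ is compact.*

Along the way we show that the approximately stable and unstable foliations of an isometry are either equal or everywhere transverse (Proposition 3.1). This was left open in [12].

D'Ambra and Gromov asked whether, more strongly, $\operatorname{Diff}(M)$ acts properly on the Lorentz metrics of a closed simply connected manifold. See [2], [9, §4.2] and [12, Question 2.10].

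**Theorem B.** *If a closed manifold of dimension at least $3$ admits a Lorentz metric, then its diffeomorphism group does not act properly on its Lorentz metrics, in any $C^k$ topology, $2\le k\le\infty$.*

**Plan.** We choose a noncompact subgroup that preserves all its limit foliations. Section 3 treats the case of two such foliations. When there is only one, we study the Jacobi equation of its leaves, which defines a function $\kappa\ge0$ (Section 4). Sections 5 and 6 exclude $\kappa>0$. When $\kappa=0$, the foliation is smooth and transversely projective (Sections 7 and 8). Section 9 proves Theorem B.

## 2. Preliminaries

A closed Lorentz surface is a torus or a Klein bottle, so let $d=\dim M\ge3$. Through Section 8, assume that $G=\operatorname{Iso}(M,g)$ is noncompact and, for a contradiction, that

**(F)** every finite-dimensional real linear representation of $\pi_1(M)$ has finite image.

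By inducing representations, (F) passes to finite covers. It implies that every flat vector bundle becomes trivial on a finite cover. Passing to a finite cover and a subgroup of finite index, we assume that $G$ preserves an orientation and a time orientation.

### Notation

Fix a future unit timelike field $T$, and measure vectors with $g+2g(T,\cdot)^2$. Put
$$R(Y,Z)=[\nabla_Y,\nabla_Z]-\nabla_{[Y,Z]},\qquad (a\wedge b)Z=g(b,Z)a-g(a,Z)b.$$

Let $P$ be the bundle of oriented frames $(e,e_1,\dots,e_{d-2},e_-)$. Here $e,e_-$ are null, $e$ is future directed, $g(e,e_-)=1$, and the $e_i$ are orthonormal and orthogonal to $e,e_-$. The group $G$ acts properly on $P$. The standard horizontal fields are written $B_Z$.

Let $A$ be the group of boosts $(e,e_-)\mapsto(ce,e_-/c)$, and let $N=\{\exp(e\wedge X):X\perp e\}$. A function of frames has *weight* $w$ if boosts multiply it by $c^w$.

On $\mathcal K=TM\oplus\mathfrak{so}(TM)$ we use Kostant's connection
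$$D_Z(v,a)=(\nabla_Zv-aZ,\ \nabla_Za-R(Z,v)).$$
Its parallel sections are the pairs $(\xi,\nabla\xi)$ with $\xi$ Killing. We call elements of $\mathcal K$ *generators*.

The canonical parallelism identifies $\mathcal K_x$ with $T_pP$, for $p$ over $x$. Under this identification, $D$-transport along a geodesic is the differential of the flow of $B_Z$. The curvature of $D$ vanishes on every generator that annihilates the components of $R$.

### The subgroup and its foliations

**Lemma 2.1.** *There is a closed noncompact subgroup $\Gamma\subset G$ whose commutators lie in a compact set.*

*Proof.* If some cyclic subgroup is not relatively compact, it is closed, and we take it. Otherwise $G^0$ is compact and $G/G^0$ is an infinite torsion group. We show that each finitely generated subgroup $\Lambda\subset G/G^0$ is finite.

If $\Lambda$ has exponential growth, Frances' theorem [4, Theorem A] says that $G$ is virtually a compact extension of $\mathrm{PSL}_2(\mathbb R)$ or of a discrete subgroup of some $\mathrm{PO}(1,k)$. The first case is impossible because $G^0$ is compact. In the second, $\Lambda$ is finite by Schur's theorem on linear torsion groups.

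Otherwise $\Lambda$ is amenable. It embeds coarsely in $\mathbb H^{d-1}$ ([5], [4, §2]), so it has polynomial growth by Tessera's theorem [11]. It is therefore virtually nilpotent, hence finite.

Thus $G/G^0$ is infinite and locally finite, so it contains an infinite abelian subgroup [6]. Take its preimage. ∎

For an isometry $f$ write $T'=f^*T$, $\lambda=-g(T,T')$ and $\ell_f=T'/\lambda$. By properness, $\lambda\to\infty$ uniformly as $f\to\infty$. The next lemma is a form of Zeghib's theorem [12].

**Lemma 2.2.** *If $f_i\to\infty$, a subsequence of $\ell_{f_i}$ converges uniformly to a Lipschitz null field. If $L$ is the line field it spans, then $L^\perp$ is tangent to a foliation $\mathcal F$ with totally geodesic leaves.*

*Proof.* Since $f$ is an isometry, $\nabla_ZT'$ has $g$-norm at most $C(|Z|+\lambda|g(Z,\ell_f)|)$. The map $T'\mapsto T'/\lambda$ from the unit hyperboloid has derivative of norm at most $1/\lambda$. Thus, up to a bounded multiple of $\ell_f$,
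$$\nabla_Z\ell_f=O\big(|Z|/\lambda+|g(Z,\ell_f)|\big).$$
Ascoli's theorem gives a Lipschitz limit $\ell$. Along any curve $\gamma$, its direction turns at rate at most $C|g(\gamma',\ell)|$. The Lipschitz Frobenius theorem gives $\mathcal F$, and Gronwall's inequality gives:

**(2.1)** A parallel null field along $\gamma$ that is orthogonal to $\gamma'$ and starts in $L$ stays in $L$.

In particular the leaves are totally geodesic. ∎

Fix a limit line field $L$ of a sequence in $\Gamma$. It is $\Gamma$-invariant: commutators are bounded, so $f^*f_i^*T$ stays at bounded hyperbolic distance from $f_i^*T$.

Let $S=L^\perp/L$, with its Euclidean metric $\langle\,,\rangle$. Let $P_L\subset P$ consist of the frames with $e\in L$. In such a frame,
$$\frac{T}{g(T,e)}=e_-+s-\tfrac12(|s|^2+t^2)e,\qquad t=\frac1{|g(T,e)|},$$
with $s$ in the span of the $e_i$. Define $s',t'$ in the same way from $T'$, and put $b=s'-s$. Intrinsically, $t$, $t'$ and $|b|$ are sections of $L$. We have
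$$2tt'\lambda=|b|^2+t^2+t'^2,$$
and $\ell_f$ approaches $L$ exactly when
$$t^2/(|b|^2+t^2+t'^2)\to0.\tag{2.2}$$

Let $\mathcal H$ be the span of the functions $h\circ\Phi$, where $h$ is a component of some $\nabla^jR$ and $\Phi$ is a composition of flows of fields $B_Z$ with $Z\perp e$.

**Lemma 2.3.**

1. *Components of $\nabla^jR$ of positive weight vanish on $P_L$.*
2. *The fields $B_Z$, $Z\perp e$, are complete on $P_L$. Thus each function in $\mathcal H$ is smooth near $P_L$.*
3. *Restricted to $P_L$, the space $\mathcal H$ is a union of finite-dimensional algebraic $AN$-modules.*

*Proof.* (1) Take bounded frames adapted to the plane of $T$ and $f_i^*T$. After boosts with factors tending to infinity, $f_i$ sends them to bounded frames. Hence the components of positive weight tend to zero. They vanish in one frame of $P_L$ at each point, and therefore in all.

(2) Along a geodesic tangent to $L$, in a parallel frame, $s,t,s',t'$ have derivatives bounded independently of $f$. So $w=(|b|^2+t^2+t'^2)^{1/2}$ is $C$-Lipschitz. For fixed $f$ we have $t\ge c_fw$ with $c_f>0$, so the geodesic has bounded speed up to time $w(0)/2C$. By (2.2), $B_e$ is complete.

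The flow of $B_e$ and the group $N$ now define an action of $\mathbb R^{d-1}$ on $P_L$. Its generators raise weights by one. By (1), for $Y\in S$,
$$R(Y,e)=e\wedge QY,$$
where $Q\in\operatorname{End}S$ has weight zero and is therefore constant on these orbits.

For $Y$ in the span of the $e_i$, bracketing with $B_Y$ preserves the span of the generators of the action, with coefficients constant on orbits. So the flow of $B_Y$ maps orbits affinely to orbits, and its existence time is constant on each orbit. It also commutes with $A$. Since $P_L/AN$ is compact, it is complete. Every other $B_Z$ with $Z\perp e$ is a multiple of $B_e$ or is $N$-conjugate to some $B_Y$.

(3) A component of weight $-j$ is a polynomial of degree at most $j$ on the orbits. The flows of the $B_Y$ preserve weight and degree, and $\mathbb R^{d-1}$ acts by finite Taylor series. ∎

### Half-boxes

A set is *saturated* if it is a union of leaves. If $O\ne M$ is nonempty, open and saturated, there is a short transversal $c:[0,1]\to M$ with $c([0,1))\subset O$ and $c(1)\notin O$. The plaques through $c([0,1))$ form a *half-box*.

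Killing fields on a half-box extend as smooth vector fields across its boundary plaque, by $D$-transport along transversals. A nonzero field has a nonzero generator on that plaque. The extension need not be Killing on the other side.

## 3. Two limit foliations

**Proposition 3.1.** *Distinct limit line fields $L,L'$ of $\Gamma$ differ at every point. Under (F), there is only one limit line field.*

The first assertion does not use (F). The set $\{L=L'\}$ is a union of common leaves. Let $U$ be a component of its complement. Since volume is preserved, we may replace $\Gamma$ by the finite-index stabilizer of $U$. Let $P_U$ be the bundle of frames over $U$ with $e\in L$ and $e_-\in L'$.

**Step 1: a hyperbolic element** (compare [12]). Put
$$r(p)=\tfrac12\log|g(T,e)/g(T,e_-)|,\qquad s_f=r\circ f-r.$$
The cocycle $s_f$ is a function on $U$, bounded uniformly for $f$ in compact sets.

Suppose $f_i\to\infty$ with limit $L''$. If $L''(x)\notin\{L(x),L'(x)\}$, then $f_ix$ leaves every compact subset of $U$. By volume preservation, this cannot happen on a set of positive measure. So $L''=L$ throughout $U$, or $L''=L'$ throughout $U$. Accordingly $s_{f_i}\to-\infty$ or $s_{f_i}\to+\infty$ at every point of $U$.

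Thus, outside a compact neighbourhood $C_0$ of the identity, each $s_f$ has one sign on $90\%$ of the volume of $U$. Let $C$ bound $|s_f|$ for $f\in C_0$, and choose $f$ with $s_f>C$ on $90\%$ of $U$. If $s_{f^j}>0$ on $90\%$ of $U$, then $s_{f^{j+1}}>C$ on $80\%$. Hence $f^{j+1}\notin C_0$, and $s_{f^{j+1}}>0$ on $90\%$. By induction, $f$ generates a noncompact closed group, and
$$r(f^jp)\to\pm\infty\quad(j\to\pm\infty)\qquad\text{for all }p\in P_U.\tag{3.1}$$

**Step 2: smoothness on $U$.** In the parallel frame along $\exp(ve)$, the line $L'$ is spanned by $e_-+\beta(v)-\frac12|\beta(v)|^2e$. Almost every point is forward recurrent and is a point of differentiability of $L'$. At such a point, (3.1) exhibits $\beta$ as a limit of its blow-ups at $0$, up to rotations. So $\beta$ is linear there, and by continuity everywhere.

Consequently $\nabla_eL'=\beta(1)$ is a smooth function of the frame and of $L'(\exp e)$. Also, $L'$ is parallel along its own leaves. The same holds with $L$ and $L'$ exchanged. Hence the first derivatives of $L,L'$ are as regular as $L,L'$, and both fields are smooth on $U$.

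**Step 3: Killing fields.** Project the Levi-Civita connection to $P_U$. This gives a parallelism by horizontal fields $B_\pm,B_i$, a boost field $\mathsf A$ and rotation fields. These are complete by Lemma 2.3, because the horizontal trajectories project to geodesics in leaves.

By recurrence and (3.1), continuous invariant functions of nonzero weight vanish on $P_U$. So the structure functions are annihilated by $\mathsf A$, $B_\pm$ and $B_0=[B_+,B_-]$, and these four fields preserve volume. Moreover, each field $Z$ of the parallelism other than $B_\pm$ satisfies $[Z,B_\pm]=a_\pm B_\pm$, and hence $[Z,B_0]=(a_++a_-)B_0$.

The span $\mathcal D$ of the four fields is therefore invariant under all flows of the parallelism. These flows define a connection on $\mathcal D$, which is flat because $\mathcal D$ annihilates the structure functions. Its parallel sections form a Lie algebra $\mathfrak s$ of Killing fields on $\widetilde U$ preserving $L$ and $L'$. They are complete, since they commute with a transitive family of complete flows.

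At a frame over $x$, let $Y_x,V_\pm,V_0\in\mathfrak s$ correspond to $\mathsf A,B_\pm,B_0$. Up to signs,
$$[Y_x,V_\pm]=\pm V_\pm,\qquad [V_+,V_-]=V_0.$$
The field $Y_x$ vanishes at $x$ and generates the boosts there.

**Step 4: the algebra at a boundary.** Suppose $U\ne M$, and take a half-box. The fields of $\mathfrak s$ are tangent to its boundary plaque, since otherwise a flow would carry a point with $L=L'$ into $U$.

Let $\mathfrak a\subset\mathfrak s$ consist of the fields whose generators along this plaque lie in $L\oplus(L\wedge L^\perp)$. It is an abelian ideal. As $x$ tends to a point $y$ of the plaque, the normalized fields $Y_x$ subconverge to an element of $\mathfrak a$ with nonzero generator $(0,e\wedge X)$ at $y$.

This holds at every $y$, so $\dim\mathfrak a\ge2$. On the plaque, the elements of $\mathfrak a$ are sections of the line bundle $L$, and the zero just found is transverse. Thus a nonempty open set of elements of $\mathfrak a$ have a zero on the plaque with nonzero nilpotent derivative.

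The ideal $\mathfrak a$ is graded by $\operatorname{ad}Y_x$ and does not contain $Y_x$. So it contains one of $V_\pm$, say $V_+$. Then $V_0\in\mathfrak a$, and the Jacobi identity shows that $V_0$ is central.

It follows that $B_\pm,B_0$ generate an abelian or Heisenberg action on $P_U$. The values of $\mathfrak a$ are everywhere spanned by the same two commuting fields $B,B'$ among these three. The orbit of $\xi\in\mathfrak a$ through a frame is the orbit of a constant combination $\alpha B+\alpha'B'$.

**Step 5: these flows are recurrent.** Put
$$m(p)=\min\{j\in\mathbb Z:r(f^jp)\ge0\}.$$
The set $\{m=0\}$ is a fundamental domain for $f$. It has finite volume because $s_f$ is bounded.

For a composition $a$ of the flows of $\mathsf A,B_\pm$, the function $c_a=m\circ a-m$ is a cocycle on the finite measure space $P_U/\langle f\rangle$. For $a=\exp\mathsf A$, its $L^1$ norm is the volume of
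$$\{p:-1\le\max_{j\le0}r(f^jp)<0\},$$
which is finite.

Now $\exp(tB_\pm)$ is conjugate to $\exp B_\pm$ by a boost of size $\log t$, and $\exp(tB_0)$ is a commutator of $\exp(\sqrt tB_+)$ and $\exp(\sqrt tB_-)$. The cocycle identity therefore gives $c_{a^j}/j\to0$ in measure for $a=\exp(\alpha B+\alpha'B')$.

This implies recurrence, by the usual counting argument. Suppose a subset $W$ of a level set of $m$ had positive measure and disjoint iterates. For all large $j\le k$, half of $a^jW$ would lie in $O(\varepsilon k)$ levels of $m$. Their total volume is $O(\varepsilon k)$, which is impossible for small $\varepsilon$.

**Step 6: conclusion.** By Fubini's theorem we can choose a frame $p$ over the half-box and $\xi\in\mathfrak a$ such that:

- $\xi$ has generator $(0,e\wedge X)\neq0$ at a boundary point $y$;
- its flow, projected to $P_U$, satisfies $\phi^{t_i}p\to p$ for some $t_i\to\infty$.

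Join $p$ to a frame $p_1$ at $y$ by a path over the half-box. Developing this path from nearby frames defines a continuous map $\Theta$ near $p$, with $\Theta(p)=p_1$. Isometries commute with development, so
$$p_1\exp(t_i\,e\wedge X)=\Theta(\phi^{t_i}p)\to p_1.$$
This is absurd. Hence $U=M$.

Under (F), $\mathfrak s$ consists of global fields on a finite cover, so $x\mapsto Y_x\in\mathfrak s$ is bounded. But the flow of $V_+$ carries $Y_x$ to $Y_x\pm tV_+$. This contradiction proves the proposition. ∎

## 4. One limit foliation: the geometry of the leaves

From now on, $\Gamma$ has a single limit $L$. Applying (2.2) to $f$ and $f^{-1}$ gives
$$(t+t')/|b|\to0\quad\text{uniformly as }f\to\infty.\tag{4.1}$$

### Killing generators

Let $\mathfrak k_x\subset\mathcal K_x$ be the common kernel of the differentials of the functions in $\mathcal H$, at any frame of $P_L$ over $x$. The family $\mathfrak k$ is closed in $\mathcal K$ and is $D$-parallel along leaves.

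**Lemma 4.1.**

1. *Each $\mathfrak k_x$ contains a nonzero generator $(0,e\wedge X)$, with $X\in S$.*
2. *Where $\dim\mathfrak k$ is locally constant, $\mathfrak k$ is $D$-parallel and is a Lie algebra of local Killing fields.*

*Proof.* (1) We use the recurrence argument of Zimmer and Gromov (see [5]), applied to $\mathcal H$. Since $\mathfrak k$ is closed, it suffices to treat points with $f_ix\to x$ for some $f_i\to\infty$.

Fix $p\in P_L$ over $x$. Along a subsequence, $f_i(pa_i)\to pk$, with $a_i\in AN$ and $k\in SO(d-2)$. Evaluation of $\mathcal H$ at $pa_i$ therefore converges to evaluation at $pk$.

The evaluations at $p$ and $pk$ have stabilizers in $AN$ that are conjugate by $k$. Choose a finite-dimensional submodule that detects both stabilizers. Real algebraic orbits are locally closed, with boundary of smaller dimension. So the two evaluations lie in one orbit, and $a_i$ is bounded modulo the stabilizer at $p$.

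If this stabilizer met $N$ trivially, it would fix a second null line. This would give $|b|\le C(t+t')$ at $x$, contrary to (4.1). Being algebraic, it therefore contains a one-parameter subgroup of $N$.

(2) A generator in $\mathfrak k_x$ also annihilates $Z(h\circ\Phi)$ for every field $Z$ of the canonical parallelism. Indeed, $d\Phi$ is computed from a linear differential equation whose coefficients belong to $\mathcal H$.

Since $L$ is Lipschitz, the transport of this generator along any geodesic $\gamma$ satisfies the equations of $\mathfrak k_{\gamma(u)}$ up to $O(u^2)$. Where the rank is constant, $\mathfrak k$ thus has zero covariant derivative. The curvature of $D$ vanishes on it. Its parallel sections are exactly the local Killing fields that continue along all leafwise paths, and these are closed under brackets. ∎

Let $X$ be as in (1), and put $\Pi=\operatorname{span}(e,X,e_-)$. The weight-zero parts $R_0$ and $(\nabla R)_0$ are annihilated by $e\wedge X$ and by boosts, hence by $\mathfrak{so}(\Pi)$.

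By the representation theory of $\mathfrak{so}(1,2)$ and the Bianchi identity, $R_0$ has constant curvature on $\Pi$, its components of types $(\Pi,\Pi,\Pi,\Pi^\perp)$ and $(\Pi,\Pi,\Pi^\perp,\Pi^\perp)$ vanish, and $(\nabla R)_0$ vanishes on $\Pi$. Put $q=-g(R(e,e_-)e,e_-)$, a continuous invariant function on $M$. We obtain
$$R(L^\perp,L^\perp)e=0,\qquad Q=Q^*,\qquad QX=qX,\qquad dq(X)=0.\tag{4.2}$$
In particular $L$ is flat along leaves. In leafwise formulas we take $e$ parallel and use it to trivialize $L$.

### The Jacobi equation

The bundle $\mathfrak n=L\oplus(L\wedge L^\perp)\subset\mathcal K$ is parallel along leaves. Its parallel sections are the pairs $(\varphi e,e\wedge\nabla\varphi)$, where $\varphi$ is constant along $L$, $\nabla\varphi\in S$, and
$$\nabla^2\varphi=\varphi Q.\tag{4.3}$$

Let $J$ be the space of solutions on the universal cover of a leaf. We regard $J_x$ as a subspace of $\mathfrak n_x$. It is cut out by requiring that the leafwise curvature of $D$ annihilate all transports along leafwise broken geodesics. These linear equations depend smoothly on the frame near $P_L$, so $J$ is closed in $\mathcal K$.

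Put $\mathfrak j=\mathfrak k\cap\mathfrak n\subset J$. At each point, some nonzero element of $\mathfrak j$ vanishes. Hence $\dim\mathfrak j\ge2$.

Equation (4.3) is also the linearized equation of a totally geodesic hypersurface, for the normal displacement $g(\cdot,e)$. In particular, $\nu(\xi)=g(\xi,e)$ defines a linear map $\nu:\mathfrak k\to J$ on each leaf.

The separation between two nearby plaques has bounded logarithmic derivative, because $L$ is Lipschitz. Normalizing it and following the holonomy gives:

**(4.4)** As two plaques converge to the plaque of $x$, their normalized separation subconverges, with its leafwise derivatives, to a positive $\psi\in J$. Over a normal displacement $\delta$, the line $L$ changes by $-\delta\,\nabla\log\psi+o(\delta)$.

Define
$$\mathcal T_x=\{\nabla\log\psi(x):\psi\in J,\ \psi>0\},\qquad E_x=\{\nabla\varphi(x):\varphi\in J,\ \varphi(x)=0\}.$$
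Let $H_x\perp E_x$ be the shortest gradient of a solution with $\varphi(x)=1$, and put
$$\kappa=q-|H|^2.$$
Both $\kappa$ and $\dim E=\dim J-1$ are upper semicontinuous. On sets where $\dim J$ is constant, $J,E,H,\kappa$ are continuous.

The next lemma adapts the study of the equation $\nabla^2\varphi=\varphi Q$ by He, Petersen and Wylie [7].

**Lemma 4.2.** *We have $Q=q$ on $E$. For $\varphi\in J$, the quantity*
$$\mu(\varphi,\varphi)=|\nabla\varphi|^2-q\varphi^2=|\nabla\varphi-\varphi H|^2-\kappa\varphi^2$$
*is constant on the leaf. For sections $\xi$ of $E$, along leaves,*
$$\nabla_Y\xi\equiv-\langle\xi,Y\rangle H\pmod E,\qquad \nabla\kappa=-2\kappa H.$$
*Finally, $\kappa\ge0$, and every $\tau\in\mathcal T$ satisfies $|\tau-H|^2\le\kappa$, so $|\tau|^2\le q$.*

*Proof.* At a zero of $\varphi$, with $\xi=\nabla\varphi$, the Ricci identity in $S$ reads
$$R(Y,Y')\xi=\langle\xi,Y\rangle QY'-\langle\xi,Y'\rangle QY.$$
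Pairing with $\xi$ shows that every vector of $E$ is an eigenvector of $Q$. Since $X\in E$, the eigenvalue is $q$.

We have $\nabla\varphi-\varphi H\in E$. Therefore $d\mu(\varphi,\varphi)=\varphi^2\alpha$, where $\alpha=2(Q-q)H-dq$ does not depend on $\varphi$. All the forms $\varphi^2\alpha$ are closed, so $\xi\wedge\alpha=0$ for $\xi\in E$. By (4.2), $\alpha(X)=0$. Hence $\alpha=0$.

Differentiating $\nabla\varphi-\varphi H$ at a zero of $\varphi$ gives the formula for $\nabla\xi$. Differentiating $\mu(\varphi,\varphi)$ at a point where $(\varphi,\nabla\varphi)=(1,H)$ gives the formula for $\nabla\kappa$.

Now follow a leafwise curve orthogonal to $T$ whose velocity, modulo $L$, is a unit vector of $E$ that is parallel for the projected connection. It exists for all time. Along it, $\kappa$ is constant and $\psi''=\kappa\psi$. Positivity on $\mathbb R$ forces $\kappa\ge0$ and $|\psi'|\le\sqrt\kappa\,\psi$. ∎

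The bound on $\tau$ also shows that $\mathcal T$ is closed.

### Two identities

We use the same letter for a Killing field in $\mathfrak j$ and for its function $\varphi$. Such fields commute. A Killing field tangent to the plaque preserves $\mathfrak n$, and preserves $\mu$ up to scale.

Let $\varphi\in\mathfrak j$ and $\xi\in\mathfrak k$ be Killing on at least one side of the plaque, and put $\omega=\nu(\xi)$. The bracket $\zeta=[\varphi,\xi]$ is tangent to the plaque, with class $\omega\nabla\varphi-\varphi\nabla\omega$ in $S$. Also
$$\nabla_e\zeta=\varphi R(e,\xi)e-(e\wedge\nabla\varphi)\nabla_e\xi=\mu(\varphi,\omega)e.$$
Consequently
$$[\varphi,[\varphi,\xi]]=2\mu(\varphi,\omega)\varphi-\mu(\varphi,\varphi)\omega.\tag{4.5}$$

Next, let $\varphi_\delta\to\varphi$ be Killing fields that belong to $\mathfrak j$ on plaques at normal displacement $\delta\psi+o(\delta)$ from a fixed plaque. On the fixed plaque,
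$$\delta^{-2}\nu(\varphi_\delta)\to\mu(\psi,\varphi)\psi-\tfrac12\mu(\psi,\psi)\varphi.\tag{4.6}$$
To check this at $x$, normalize $\psi(x)=1$. Follow a null geodesic with velocity $e_-$ from $x$ to the nearby plaque, and transport back a frame adapted to that plaque. Killing fields are Jacobi fields, so
$$\varphi_\delta(x)=\varphi e+\delta\nabla\varphi+\tfrac12\delta^2\varphi R(e_-,e)e_-+O(\delta^3),$$
where the right side uses the data of $\varphi_\delta$ on the nearby plaque. The line $L(x)$ is spanned by $e+\delta\tau_\delta-\frac12\delta^2|\tau_\delta|^2e_-$, with $\tau_\delta\to\nabla\psi$. Taking the inner product gives (4.6).

## 5. Positive $\kappa$ forces $\dim E=1$

We construct a leafwise vector field that expands volume faster than the single transverse direction can compensate.

A *screen* is a projection $\eta:L^\perp\to L$ all of whose leafwise derivatives are continuous. The field $T$ defines one. Write $\widehat Y\in\ker\eta$ for the lift of $Y\in S$, and put
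$$\chi(Z)=\nabla_Z\eta\in S,\qquad\sigma=-\chi(e).$$
For $Y$ parallel along $L$, we have $[\widehat Y,e]=-\langle\sigma,Y\rangle e$. The Ricci identity for $\eta$ becomes
$$\nabla_{\widehat Y}\sigma+\langle\sigma,Y\rangle\sigma+\nabla_e\big(\chi(\widehat Y)\big)=QY.\tag{5.1}$$

**Lemma 5.1.** *For each $\varepsilon>0$ there is a screen with $|\sigma|^2\le q+\varepsilon$.*

*Proof.* Start with the screen of $T$. Consider segments of $L$-geodesics whose affine length, divided by the value of $t$ at either endpoint, tends to infinity. We claim that every limit of the means of $\sigma$ over such segments, based at their initial points, lies in $\mathcal T$.

Use leafwise coordinates $(y,v)$ around a segment, with $e=\partial_v$ and $y$ in a ball of fixed size in the local quotient by $L$. Write $\eta=dv-a$. Then $\sigma=\partial_va$, and (5.1) reads
$$\nabla_Y\sigma+\partial_v\big(a(Y)\sigma+\chi(\widehat Y)\big)=QY.$$
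Choose graphs $v_1(y),v_2(y)$ through the endpoints, with $dv_j-a=O(t)$. The functions $\varphi=v_2-v_1$ and $\xi=\int_{v_1}^{v_2}\sigma\,dv$ satisfy
$$d\varphi=\xi+O(t),\qquad\nabla\xi=\varphi Q+O(t),\qquad|\xi|\le C\varphi,$$
where the errors involve only the endpoints.

After normalization, they converge to a positive solution of (4.3) on the ball. Its logarithmic gradient at each point is again a limit of the same kind. So the solution continues along every leafwise path, which proves the claim.

For large $f$, the derivative of $|b|$ along $L$ is bounded independently of $f$. Define a new screen at $x$ by averaging $\eta$, using parallel transport, over the $L$-segment of length $\delta|b|(x)$ starting at $x$. Its $\sigma$ is the mean of the old one, plus $O(\delta)$. Take $\delta$ small and then $f$ large. The claim applies by (4.1), and Lemma 4.2 gives the bound. ∎

**Proposition 5.2.** *If $\kappa(x)>0$, then $\dim E_x=1$.*

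*Proof.* Let $k$ be the largest value of $\dim E$ on $\{\kappa>0\}$, and suppose $k\ge2$. The set $K=\{\dim E\ge k\}$ is closed and saturated. Let $\kappa_*>0$ be the maximum of $\kappa$ on $K$, attained on the compact set $K_*$.

The compact sets $K\cap\{\kappa\ge c\}$ shrink to $K_*$ as $c\uparrow\kappa_*$. Near $K_*$, the dimension of $E$ on $K$ is $k$. On $K_*$, Lemma 4.2 gives $H=0$, $q=\kappa_*$ and $\nabla E=0$.

Take a screen from Lemma 5.1, and let $\sigma^E$ be the projection of $\sigma$ to $E$. On $K\cap\{\kappa>0\}$ define
$$W=\widehat{\sigma^E}+\Big(\sum_i\langle\chi(\widehat Y_i),Y_i\rangle\Big)e,$$
where $(Y_i)$ is an orthonormal basis of $E$. This field does not depend on the choice of $e$, and $W\kappa=0$. Taking the trace of (5.1) over $E$ shows that the leafwise trace of $\nabla W$ equals $k\kappa_*$ on $K_*$.

A positive section $\rho$ of $L^*\cong TM/L^\perp$ defines a volume density on leaves, by contraction with the volume form. For this density,
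$$\operatorname{div}_\rho W=\operatorname{tr}\nabla W+W\log\rho.$$
Take $\varepsilon$ small and then $c$ close to $\kappa_*$. Since $k\ge2$, on $K\cap\{\kappa\ge c\}$ we have
$$|W\log\rho|\le\tfrac32\kappa_*\quad\Longrightarrow\quad\operatorname{div}_\rho W>0.\tag{5.2}$$
Three kinds of density satisfy this hypothesis:

- Positive elements of $J$, by Lemma 4.2.
- Sufficiently small separations between plaques, by (4.4).
- The density $1/|b|$, where now $b=f^*\eta-\eta$ and $f$ is large.

For the third, differentiate $b$ and use $(f^*\eta)(W)=b(W)+O(t)$. This gives
$$\nabla_Wb=-b(W)\,f^*\sigma+O(t+t').$$
The estimate (4.1) still holds for this $b$, so $|W\log|b||\le q+\varepsilon+o(1)$.

Choose a smooth function $\beta\ge0$ that is positive exactly on $(c,\infty)$. In foliation boxes, the volume of $M$ disintegrates into leafwise densities given almost everywhere by positive elements of $J$. A partition of unity and Fubini's theorem show that the divergence of $\beta(\kappa)W$ has integral zero over $K$. By (5.2), the set $K\cap\{\kappa>c\}$ has measure zero.

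Thus $K$ is nowhere dense near $K_*$. So some leaf $F\subset K$ meets $\{\kappa>c\}$ and is isolated in $K$ on one side. On $F$, let $\rho_1$ be the separation from the next point of $K$ on that side, measured along the flow of $\pm T$ and possibly infinite. For small $\delta$, put
$$\rho=\min(\rho_1,\ \delta/|b|).$$
This density is locally Lipschitz. It has finite mass, since the transverse segments of width $\rho$ issuing from $F$ are disjoint.

The leaf $F$ is complete for the auxiliary Riemannian metric. The field $\beta(\kappa)W$ and its divergence are bounded. Stokes' theorem with distance cutoffs therefore gives
$$\int_F\beta(\kappa)\,(\operatorname{div}_\rho W)\,\rho=0.$$
This contradicts (5.2). ∎

## 6. The function $\kappa$ vanishes

**Proposition 6.1.** *Under (F), $\kappa\equiv0$.*

*Proof.* Put $U=\{\kappa>0\}$. By Proposition 5.2 it is open. It is the union of the leaves on which $\mu$ is indefinite. On $U$, the space $J=\mathfrak j$ is a Lorentzian plane. Suppose $U\ne\emptyset$, and let $O$ be a component of the open dense subset of $U$ where $\dim\mathfrak k$ is locally constant.

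**Step 1: the Lie algebra.** Fix a plaque in $O$. By (4.5), $\ker\nu$ is the normalizer of $J$ in $\mathfrak k$. It preserves each null line of $J$. By (4.6), $\nu(\mathfrak k)$ contains every $\psi$ arising in (4.4) from this plaque and nearby ones. In particular $\nu\ne0$.

Given $\xi$ with $\nu(\xi)\neq0$, choose a null $n_1\in J$ with $\mu(n_1,\nu(\xi))\ne0$. By (4.5), a multiple $\zeta$ of $[n_1,\xi]$ satisfies $[\zeta,n_1]=2n_1$.

Let $\mathfrak r$ be the radical of $\mathfrak k$. Elements of $[\mathfrak k,\mathfrak r]$ are ad-nilpotent, so neither $\xi$ nor $n_1$ lies in $\mathfrak r$. Thus $\nu(\mathfrak r)=0$, and
$$[\mathfrak r,n_1]\subset\mathfrak r\cap\mathbb Rn_1=0.$$
The centralizer of $\mathfrak r$ is a reductive ideal containing $n_1$ and $\zeta$. Hence $n_1$ lies in a semisimple ideal. Since $n_1$ is nilpotent, it belongs to an $\mathfrak{sl}_2$-triple.

The rank of $\operatorname{ad}n_1$ is at most $1+\operatorname{rank}\nu\le3$. It is even, being the dimension of an adjoint orbit of a semisimple algebra. So it equals $2$. The triple therefore spans an ideal $\mathfrak s_1$, and $\mathfrak k$ is the sum of $\mathfrak s_1$ and its centralizer.

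Let $n_2$ span the other null line. It commutes with $n_1$ and is an eigenvector of $\operatorname{ad}\zeta$, so it centralizes $\mathfrak s_1$. There are two possibilities:

- If $\mu(n_2,\nu(\mathfrak k))\ne0$, then $n_2$ lies in a second $\mathfrak{sl}_2$ ideal. The normalizer of $J$ has codimension $2$, so $\operatorname{rank}\nu=2$.
- Otherwise $\operatorname{rank}\nu=1$. Then $\mathfrak k=\mathfrak s_1+\ker\nu$, and $\mathbb Rn_2$ is an ideal.

**Step 2: boundary plaques lie in $U$.** Take a half-box in $O$, with transversal $c(u)$. There are finitely many $\mathfrak{sl}_2$ ideals. Along a sequence $u\to1$, the two null lines of $J_u$ therefore converge in complementary ideals of $\mathfrak k$, so their limits are distinct.

These limits are $\mu$-null in $J_{c(1)}$. The plane they span contains a nonzero function vanishing at $c(1)$, on which $\mu>0$. So $\mu$ is indefinite there, and $c(1)\in U$.

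Thus $J_u\subset\mathfrak k$ is continuous on $[0,1]$, and $\ker\nu_u$ is its normalizer throughout. The two possibilities in Step 1 are closed and mutually exclusive conditions on the pair of null lines. Hence $\operatorname{rank}\nu_u$ is constant on $[0,1]$.

**Step 3: $\dim\mathfrak k$ does not jump at $c(1)$.** For almost every $u$, (4.4) gives $\psi_u\in J_u$ such that, at $c(u)$,
$$\psi_u=g(c',e),\qquad\nabla_{c'}e\equiv-\nabla\psi_u\pmod L.$$
By Steps 1 and 2, there is a bounded measurable family $\xi_u\in\mathfrak k$ with $\nu_u(\xi_u)=\psi_u$. Let $\Lambda_u$ be its flow, starting at a time $u_0$ close to $1$.

We have $c'-\xi_u\perp e$ and $\nabla_{c'}e-\nabla_e\xi_u\in L$. So the null line $\Lambda_u^{-1}L(c(u))$ moves by parallel transport, in directions orthogonal to itself. By (2.1), $\Lambda_u$ carries the plaque of $c(u_0)$ to that of $c(u)$.

For a frame $p\in P_L$ at $c(u_0)$, the functions in $\mathcal H$ are therefore constant along $\Lambda_up$. By continuity this holds up to $u=1$. Their values determine the equations of $\mathfrak k$ in that frame. Hence $\dim\mathfrak k_{c(1)}$ equals the dimension on $O$.

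**Step 4: conclusion.** Let $\Sigma\subset U$ be the set where $\dim\mathfrak k$ is not locally constant. If $\Sigma\ne\emptyset$, choose $x\in\Sigma$ where the dimension is least. By semicontinuity, the dimension is constant on $\Sigma$ near $x$. By Step 3, it has the same value on the complementary intervals of a short transversal through $x$. This contradicts $x\in\Sigma$.

So $O$ is a component of $U$, and Step 2 gives $O=M$. By (F), $\mathfrak k$ consists of global Killing fields on a finite cover.

Along the flow of $n_1$, the bounded function $g(\zeta,n_2)$ has derivative $-2g(n_1,n_2)$, which is constant on orbits. Hence $g(n_1,n_2)\equiv0$. But the second derivative of $g(n_1,n_2)$ along a null geodesic leaving the original plaque with velocity $e_-$ is $2\mu(n_1,n_2)\ne0$. This is a contradiction. ∎

## 7. A null Killing field

Now $\mathcal T_x=\{H_x\}$ at every point. Each leaf has a positive solution $\psi$, unique up to scale, and $\mu$ is positive semidefinite with kernel $\mathbb R\psi$. Since $\mathcal T$ is closed, $H$ is continuous. By (4.4), $L$ is of class $C^1$, with
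$$\nabla_Ze\equiv-g(Z,e)H\pmod L.\tag{7.1}$$

Near a frame $p\in P_L$, choose a maximal independent set of equations defining $J_p$. The shortest gradient among their solutions with $\varphi=1$ is a smooth function $\Psi$ on a neighbourhood of $p$ in $P$. We have
$$H=\Psi\quad\text{at nearby frames of }P_L\text{ with }\dim J=\dim J_p.\tag{7.2}$$

**Proposition 7.1.** *The line field $L$ is smooth and is spanned by a global Killing field $V$.*

*Proof.* Let $\mathcal L\subset\mathcal K$ be the continuous line bundle spanned by $(e,e\wedge H)$. We show that it is $D$-parallel.

**On an open dense set.** Work where $\dim J$, $\dim\mathfrak k$ and $\dim\mathfrak j$ are locally constant. There $L$ is smooth, by (7.1) and (7.2). Index the plaques of a small box by $u$.

Add to $B_{e_-}$ the vertical field given by $e_-\wedge\Psi$. The resulting field is tangent to $P_L$ and transverse to the plaques. It commutes with $\mathfrak k$, because $\Psi$ is built from curvature and transport. A field in $\mathfrak j_u$ is tangent to $P_L$ over plaque $u$, hence over the whole box. So it preserves $\mathcal F$.

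The $\mathcal F$-preserving fields of $\mathfrak k$ induce a finite-dimensional Lie algebra of vector fields on the $u$-interval. On an open dense set, this algebra is locally zero or transitive. In the transitive case, Lie's classification shows that an element with zero $2$-jet at a point is zero.

Since $\psi\in\ker\mu$, formula (4.6) shows that the elements of $\mathfrak j_u$ induce fields with zero $2$-jet at $u$. Therefore, on an open dense set, they are tangent to all nearby plaques.

There, $\mathfrak j_u$ and $\mathfrak j_{u'}$ normalize each other. Both are abelian, so an element of $\mathfrak j_{u'}$ acts on $\mathfrak j_u$ with square zero. It preserves $\mu$ up to scale, so it acts trivially modulo $\ker\mu$. By symmetry,
$$[\mathfrak j_u,\mathfrak j_{u'}]\subset\mathbb R\psi_u\cap\mathbb R\psi_{u'}.\tag{7.3}$$

For Killing fields and a geodesic $\gamma$, one has
$$g([\xi,\xi'],\gamma')=g(\nabla_{\gamma'}\xi,\xi')-g(\xi,\nabla_{\gamma'}\xi').\tag{7.4}$$
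Take $\gamma$ transverse, and apply this to a smooth family of nonzero fields $\xi_u\in\mathfrak j_u$ vanishing at $\gamma(u)$. It shows that the bracket (7.3) is nonzero when $u'-u$ is small and nonzero. So a single Killing field spans $L$ on nearby plaques, with generator in $\mathcal L$.

Thus $\mathcal L$ is parallel and flat on a dense open set. By continuity, the same holds wherever $L$ is smooth.

**Everywhere.** Let $\Sigma$ be the set of points near which $L$ is not smooth. It is closed and nowhere dense. It is saturated, since the exponential map propagates smoothness along leaves.

Suppose $\Sigma\neq\emptyset$, and choose $x\in\Sigma$ with $\dim J$ least. Then (7.2) holds on $\Sigma$ near $x$. Trivialize $\mathcal K$ by $D$-transport along any short transversal near $x$. The curve $\mathcal L(u)$ is continuous, is locally constant off $\Sigma$, and agrees on $\Sigma$ with a $C^1$ curve $\widetilde{\mathcal L}(u)$.

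The curve $\widetilde{\mathcal L}$ takes equal values at the two ends of each complementary interval with endpoints in $\Sigma$. Such intervals accumulate at each nonisolated point of $\Sigma$, so $\widetilde{\mathcal L}'=0$ at those points. By Sard's theorem in dimension one, each coordinate of $\mathcal L(u)$ has image of measure zero. Being continuous, it is constant.

So $\mathcal L$ is parallel near $x$, hence smooth, contrary to $x\in\Sigma$. Therefore $\mathcal L$ is a flat line bundle on $M$. Its holonomy is positive, hence trivial by (F). ∎

## 8. A transverse projective structure

Put $m=\dim\mathfrak j-1\ge1$. By Section 7, there is an open dense saturated set $\Omega$ on which $\dim\mathfrak k$ and $m$ are locally constant and $[\mathfrak j_u,\mathfrak j_{u'}]\subset\mathbb RV$ for nearby plaques.

On $\Omega$, choose bases $\xi_i(u)$ of $\mathfrak j_u/\mathbb RV$ depending smoothly on a transverse coordinate $u$. Define
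$$\Delta(u,u')=\det\big([\xi_i(u),\xi_j(u')]/V\big),\qquad
\varpi(u)=\frac6m\,\partial_u\partial_{u'}\log\left|\frac{\Delta(u,u')}{(u'-u)^m}\right|\,\Bigg|_{u'=u}.$$
The computation below shows that the quotient is smooth and nonzero near the diagonal.

A change of bases multiplies $\Delta$ by a factor $a(u)a(u')$, so it does not affect $\varpi$. The Killing fields continue along leaves. Hence every holonomy map or coordinate change $\vartheta$ satisfies
$$\varpi_{\rm source}=(\varpi_{\rm target}\circ\vartheta)\,\vartheta'^2+\mathcal S(\vartheta),\tag{8.1}$$
where $\mathcal S$ is the Schwarzian derivative.

**Lemma 8.1.** *In a fixed finite smooth foliation atlas, $\varpi$ is bounded on $\Omega$.*

*Proof.* It suffices to use the parameter of a null geodesic $\gamma$ with $g(\gamma',V)=1$ and with initial velocity in a compact set. Identify $S$ with $\{V,\gamma'\}^\perp$, and put
$$\mathcal X=\{X:(0,V\wedge X)\in\mathfrak j\}\subset E.$$
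Choose an orthonormal frame $X_i$ of $\mathcal X$ along $\gamma$ such that $Y_i=\nabla_{\gamma'}X_i$ is orthogonal to $\mathcal X$. We have $Y_i\in S$, because $\nabla_{\gamma'}V=-H\perp X_i$.

Let $\xi_i(u)$ have generator $(0,V\wedge X_i)$ at $\gamma(u)$, and put $\delta=u'-u$. By (7.4) and the Jacobi equation, in a parallel frame,
$$[\xi_i(u),\xi_j(u')]/V=-\delta\,g\big(X_i(u),X_j(u')\big)-\tfrac{\delta^3}6\,g\big(R(\gamma',X_i)\gamma',X_j\big)+O(\delta^4).$$
It follows that
$$\varpi=\frac1m\sum_i\Big(6|Y_i|^2-2g\big(R(\gamma',X_i)\gamma',X_i\big)\Big).$$

It remains to bound $Y=Y_i$. Write $X=X_i$, and let $p$ be a frame at $\gamma(u)$ with $e=V$ and $e_-=\gamma'$. The Killing fields $d\xi_i/du$ and $V$ have generators
$$(X,\ X\wedge H+e\wedge Y)\qquad\text{and}\qquad(e,\ e\wedge H).$$
Regard these as constant fields for the canonical parallelism.

Starting at $p$, follow the first field plus $-\langle s,X\rangle$ times the second, where $s_j=g(T,e_j)/g(T,V)$ as in Section 2. Call the resulting curve $p(z)$. Its projection stays in the leaf, is orthogonal to $T$, and has unit speed. The curve is traced by Killing flows, so the functions in $\mathcal H$ are constant along it. Both $e$ and $V$ are parallel along it, so $e=V$ throughout.

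Differentiating $s$ gives
$$\frac{ds}{dz}=Y-\langle s,H\rangle X+O(1).\tag{8.2}$$
The error is the class in $S$ of the derivative of $T/g(T,V)$, so it has a bound $C$ depending only on $g,T,V$. In particular, $p(z)$ exists for all $z$.

The frames $p(z)\exp(-e\wedge s(z))$ have $e=V$ and $s=0$, so they stay in a compact set. Therefore each function in $\mathcal H$ is bounded on the frames $p\exp(-e\wedge s(z))$.

In a sufficiently large finite-dimensional submodule of $\mathcal H$, evaluation at $p$ has stabilizer $\exp(e\wedge\mathcal X)$ in $N$. Orbits of unipotent linear groups are closed, so $s(z)$ is bounded modulo $\mathcal X$. Since $Y\perp\mathcal X$, equation (8.2) forces $|Y|\le C$. ∎

**End of the proof of Theorem A.** In each chart, extend $\varpi$ by its upper limit from $\Omega$. The extension is bounded and measurable. It still satisfies (8.1), because $\Omega$ is dense and saturated and the holonomy maps are smooth.

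In each chart, take two independent solutions of
$$y''+\tfrac12\varpi y=0.$$
Their ratio is a $C^1$ local diffeomorphism to $\mathbb{RP}^1$. By (8.1), these maps differ on overlaps by Möbius transformations.

The resulting monodromy in $\mathrm{PGL}_2(\mathbb R)$ is finite by (F). So a finite cover of $M$ admits a $C^1$ submersion onto a circle. That cover has positive first Betti number, which contradicts (F). ∎

## 9. Proof of Theorem B

The construction is modelled on the two extensions of a metric across a Killing horizon, as in Misner's example.

A closed Lorentz manifold contains a smooth closed timelike curve. Traversing it twice if necessary and perturbing it, we make it embedded, with trivial normal bundle.

A Lorentz metric for which a given vector is timelike is determined by three convex pieces of data: the vector's negative squared length, a complementary hyperplane, and a Euclidean metric on the quotient. We may therefore modify the metric so that on a tube $S^1\times D^{d-1}$ it is
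$$-d\theta^2+dr^2+r^2g_{S^{d-2}},\qquad r\le4.$$

Choose smooth functions $a,\beta$ of $r$, with $a-1$ and $\beta$ supported in $(\frac12,\frac72)$, such that:

- $a\ge0$, $a(4-r)=a(r)$, and $a$ vanishes exactly at $1$ and $3$;
- $\beta(4-r)=-\beta(r)$ and $\beta(1)=1$.

For $0\le\varepsilon\le1$, put $a_\varepsilon=\varepsilon+(1-\varepsilon)a$ and
$$g^\pm_\varepsilon=-a_\varepsilon\,d\theta^2\pm2\beta\,d\theta\,dr+dr^2+r^2g_{S^{d-2}}.$$
Since $a_\varepsilon+\beta^2>0$, these define Lorentz metrics on $M$, including at $\varepsilon=0$. They depend smoothly on $\varepsilon$.

For $\varepsilon>0$, define
$$f_\varepsilon(\theta,r,\omega)=\Big(\theta+\int_0^r\frac{2\beta}{a_\varepsilon},\ r,\ \omega\Big).$$
By symmetry the total integral is zero, so $f_\varepsilon$ extends by the identity to $M$. Direct substitution gives
$$f_\varepsilon^*g_\varepsilon^+=g_\varepsilon^-.$$
Both families of metrics converge in $C^\infty$ as $\varepsilon\to0$. But $1/a$ is not integrable near $r=1$, so no sequence $f_{\varepsilon_i}$ with $\varepsilon_i\to0$ is equicontinuous. The action is not proper. ∎

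**Remark.** Theorem B applies to $S^3$. It therefore contradicts the assertions in [12, Theorems 2.12 and 2.13], also recalled in [9, §4.2], that nonproperness always produces a lightlike geodesic foliation and cannot occur on $S^3$. The maps $f_\varepsilon$ are the identity on an open set, whereas a divergent sequence of isometries of one fixed metric has derivatives diverging everywhere. The proof of Theorem A does not use those assertions.

## References

Theorem numbers refer to the arXiv versions where these are listed.

1. G. D'Ambra, *Isometry groups of Lorentz manifolds*, Invent. Math. 92 (1988), 555–565.
2. G. D'Ambra and M. Gromov, *Lectures on transformation groups: geometry and dynamics*, Surveys in Differential Geometry 1 (1991), 19–111.
3. C. Frances, *Lorentz dynamics on closed 3-manifolds*, arXiv:1804.08695.
4. C. Frances, *Isometry group of Lorentz manifolds: a coarse perspective*, arXiv:2102.09213.
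5. M. Gromov, *Rigid transformations groups*, in Géométrie différentielle (Paris, 1986), Hermann, 1988.
6. P. Hall and C. R. Kulatilaka, *A property of locally finite groups*, J. London Math. Soc. 39 (1964).
7. C. He, P. Petersen and W. Wylie, *Warped product rigidity*, Asian J. Math. 19 (2015).
8. K. Melnick and V. Pecastaing, *The conformal group of a compact simply connected Lorentzian manifold*, J. Amer. Math. Soc. 35 (2022), 81–122.
9. P. Mounoud, *Feuilletages totalement géodésiques, flots riemanniens et variétés de Seifert*, arXiv, 2004.
10. P. Piccione and A. Zeghib, *On the isometry group and the geometric structure of compact stationary Lorentzian manifolds*, arXiv:1002.0814.
11. R. Tessera, *On coarse embeddings of amenable groups into hyperbolic graphs*, arXiv:2010.07205.
12. A. Zeghib, *Isometry groups and geodesic foliations of Lorentz manifolds. Part I*, Geom. Funct. Anal. 9 (1999), 775–822; arXiv:dg-ga/9711015.
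13. A. Zeghib, *Geodesic foliations in Lorentz 3-manifolds*, Comment. Math. Helv. 74 (1999).
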